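\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Hp}{\mathscr{H}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Pc}{\mathscr{P}ic}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\BGL}{BGL}
\DeclareMathOperator{\BPGL}{BPGL}
\DeclareMathOperator{\hocolim}{hocolim}

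\begin{document}
\title{The integral Picard groups and Brauer groups of Hurwitz stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral Picard group and the Brauer group of the Hurwitz stack of primitive degree $k\geq 4$ covers of a curve of any genus, fixed or varying, when the branch divisor has degree greater than $5k$. The Brauer group is that of the Picard stack of the target, and the Picard group has one further generator, the Hodge class. For covers of $\pp^1$ of degree $k\geq 6$, the same holds in every genus $g\geq 4$.
\end{abstract}
\maketitle

\section{Introduction}
We work over $\cc$. Write $\Hp_{k,g}$ for the stack of degree $k$ covers of a genus $0$ curve by a smooth connected curve of genus $g$, with arbitrary ramification. A superscript $s$ will denote the locus of simply branched covers. The group $\Pic(\Hp_{k,g})$ was found by Arsie--Vistoli \cite{AV} for $k=2$ and by Bolognesi--Vistoli \cite{BV} for $k=3$. Using the structure theorems for covers of low degree, Canning--Larson \cite{CL} proved that it is $\zz^2$ for $k=4,5$ and $g\geq3$.

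The results in the literature for higher degrees discard some or all of the torsion. The Picard rank conjecture, $\Pic(\Hp^s_{k,g})\otimes\qq=0$, was proved for $k\leq5$ in \cite{SF,DP}, for $k\geq g$ by Mullane \cite{Mu}, for $g\gg k$ by Landesman--Levy \cite{LL1}, and in all cases by Wen \cite{We}. Landesman--Levy also compute the group after inverting $2\cdot k!$, for $g\gg k$. For targets of higher genus, Bianchi \cite{Bi} studies the stable rational cohomology, building on \cite{LL2}. The Brauer group is known for $k=2$ \cite{DLP}.

Here we extend the theorem of Canning--Larson to all degrees, to targets of any genus, and to the Brauer group. Fix a smooth projective family $\mathscr B\to S$ of connected genus $h$ curves over a smooth connected quotient stack $S$. Let $\Hp$ be the stack of degree $k$ covers $f\colon C\to B$ of the fibers, with $C$ smooth and connected and branch divisor of degree $b=2n$, that are \emph{primitive}: they do not factor through a nontrivial \'etale cover of $B$. Write $g$ for the genus of $C$. The universal genus $0$ curve over $S=\BPGL_2$ gives $\Hp=\Hp_{k,g}$, with $n=g+k-1$.

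The Tschirnhausen bundle $E=(f_*\O_C/\O_B)^\vee$ has degree $n$. Its determinant therefore defines a map from $\Hp$ to the stack $\Pc^n$ of degree $n$ line bundles on the fibers of $\mathscr B\to S$. Let $\lambda$ be the Hodge class of $C$.

\begin{thm}\label{main}
Let $k\geq4$, and assume that either
\begin{enumerate}
\item[(a)] $b>5k$, or
\item[(b)] $h=0$, $k\geq6$ and $g\geq4$.
\end{enumerate}
Then pullback along $\det E$ gives isomorphisms
\[
\Pic(\Hp)\cong\Pic(\Pc^n)\oplus\zz\lambda \qquad\text{and}\qquad \Br(\Hp)\cong\Br(\Pc^n).
\]
When $h=0$, $k\geq6$ and $g=3$, the first isomorphism holds and the second fails.
\end{thm}

\begin{cor}\label{explicit}
Let $k\geq4$.
\begin{enumerate}
\item We have $\Pic(\Hp_{k,g})\cong\zz^2$ for all $g\geq3$. Under (a) or (b), we have
\[
\Br(\Hp_{k,g})\cong\begin{cases}\zz/2\zz&\text{if $g+k-1$ is even}\\ 0&\text{if $g+k-1$ is odd.}\end{cases}
\]
\item For a fixed target with Jacobian $J$ and $b>5k$, we have $\Pic(\Hp)\cong\Pic(J)\oplus\zz^2$ and $\Br(\Hp)\cong\Br(J)$.
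\item For the universal curve over $\M_h$ and $b>5k$, we have $\Pic(\Hp)\cong\zz^4$ if $h\geq3$, and $\Br(\Hp)=0$ if $h\geq4$.
\end{enumerate}
\end{cor}

\begin{rem}
For $h\geq1$ we do not know whether $5k$ can be replaced by a constant independent of $k$. For $h=0$, $k\geq 4$ and $g\geq4$, the theorem determines the Brauer group except for nine pairs: $k=4$ with $g\leq7$, and $k=5$ with $g\leq8$.
\end{rem}

Removing the divisors of non-simple branching gives the next result. Part (1) has the same form as the answer in \cite{CL} for $k=4,5$.

\begin{cor}\label{simple}
\leavevmode
\begin{enumerate}
\item For $k\geq6$ and $g\geq3$, we have
\[
\Pic(\Hp^s_{k,g})\cong\begin{cases}\zz/(8g+8k-12)\zz\oplus\zz/12\zz&\text{if $g+k-1$ is even}\\ \zz/(4g+4k-6)\zz\oplus\zz/12\zz&\text{if $g+k-1$ is odd.}\end{cases}
\]
\item For the universal curve over $\M_h$ with $h\geq3$, $k\geq4$ and $b>5k$, we have
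\[\Pic(\Hp^s)\cong\zz^2\oplus\zz/2\zz\oplus\zz/12\zz.\]
\end{enumerate}
\end{cor}

Section \ref{stacks} reduces Theorem \ref{main} to a statement about low-degree cohomology. In Section \ref{arcs}, we prove homological stability for covers of a surface with boundary, in an explicit range. Section \ref{bands} reduces the stable calculation to covers of a disc, which we treat in Section \ref{disc}. In Section \ref{closed}, we return to closed targets and prove the theorem and its corollaries.

\section{Hurwitz stacks}\label{stacks}
\subsection{Reduction to cohomology}
By $\Br$ we mean the torsion subgroup of $H^2_{\text{\'et}}(-,\Gm)$. Call a map $X\to Y$ a \emph{$3$-equivalence over $R$} if the singular cohomology $H^i(Y,X;R)$ vanishes for $i\leq3$. We omit $R$ when this holds for $\zz$ and for every $\zz/r\zz$. That is the case if the map is bijective on integral homology in degrees at most $2$ and surjective in degree $3$.

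We use two standard facts repeatedly. Deleting a closed analytic subset of codimension at least $2$ from a complex manifold preserves $\pi_1$ and $H_2$, and the inclusion is a $3$-equivalence. Also, a map of fibrations over a common base is a $3$-equivalence over $R$ if it is one on fibers.

\begin{thm}\label{top}
Under (a) or (b), the map $\Phi=(\det E,\lambda)\colon\Hp\to\Pc^n\times B\Gm$ is a $3$-equivalence. If $h=0$, $k\geq6$ and $g=3$, it is a $3$-equivalence over $\zz$.
\end{thm}

A factor of $B\Gm$ adds $\zz$ to the Picard group and does not change the Brauer group. So the isomorphisms in Theorem \ref{main} follow from Theorem \ref{top} and the next lemma.

\begin{lem}\label{hodge}
A morphism of smooth connected quotient stacks that is a $3$-equivalence over $\zz$ is an isomorphism on $\Pic$. If it is a $3$-equivalence, it is also an isomorphism on $\Br$.
\end{lem}
\begin{proof}
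For the first claim, we may replace the stacks by the approximating algebraic spaces of \cite{EG}. For a smooth separated algebraic space $X$, there is a functorial exact sequence
\[
0\to H^1(X,\cc)/(F^1+H^1(X,\zz(1)))\to\Pic(X)\xrightarrow{c_1}H^2(X,\zz(1)).
\]
The Lefschetz $(1,1)$ theorem on a smooth compactification shows that a rational class is algebraic exactly when it lies in $W_2\cap F^1$. The Kummer sequence shows that an integral class with a nonzero multiple in the image of $c_1$ is itself in that image. Thus the kernel and image of $c_1$ are determined by the mixed Hodge structures on $H^1$ and $H^2$, on which our morphism is an isomorphism. The second claim follows from the sequences $0\to\Pic/r\to H^2(\mu_r)\to\Br[r]\to0$.
\end{proof}

\subsection{Targets with boundary}\label{bordered}
Let $\Sigma$ be a compact connected oriented surface with one boundary circle and a base point on it. All covers of $\Sigma$ have degree $k$ and are unbranched over $\partial\Sigma$. A cover is \emph{full} if its monodromy group is $S_k$.

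Let $\Hur(b,\sigma)$ be the space of full covers with total ramification $b$, sheets numbered over the base point, and boundary monodromy $\sigma\in S_k$. Any complex structure on $\Sigma$ makes it a complex manifold of dimension $b$. The covers with exactly $b-c$ branch points form a smooth stratum of codimension $c$. Each of them has at least $b-2c$ simple branch points.

For a transposition $\tau$, inserting a simple branch point near the boundary gives a map
\[
\mu_\tau\colon\Hur(b-1,\sigma\tau)\to\Hur(b,\sigma).
\]
A word $w$ in transpositions gives a composite $\mu_w$, whose homotopy class depends only on the braid orbit of $w$. We define $\lambda\in H^2(\Hur(b,\sigma);\zz)$ by capping the source with discs. The maps $\mu_w$ preserve $\lambda$, since inclusions of subsurfaces do.

We need the Clebsch--Hurwitz theorem \cite{Kl}: \emph{words of given length and product that generate $S_k$ form a single braid orbit}. It has the following consequence.

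\smallskip
\noindent $(*)$ \emph{If the graph on $\{1,\dots,k\}$ whose edges are the letters of $w$ contains a cycle, then $w$ is braid equivalent to a word ending in two equal letters.}
\smallskip

Indeed, let $\tau$ be the first letter that creates a cycle. It joins two vertices of one tree in the forest of earlier letters. By the theorem applied to that tree, we can rearrange the earlier letters so that they end in $\tau$. The pair $(\tau,\tau)$ can then be moved to the end.

\begin{lem}\label{full}
Let $b\geq4$. Among primitive covers of a closed curve, those that are not full have codimension at least $2$. The same holds among connected covers of a disc if $k\geq5$.
\end{lem}
\begin{proof}
Outside codimension $2$, all local monodromies are transpositions, except possibly one $3$-cycle or double transposition. The transpositions in the monodromy group generate the symmetric groups of a system of blocks of size at least $2$. Transpositions and $3$-cycles fix every block, and a double transposition can at most exchange two blocks of size $2$. So the intermediate cover defined by the blocks has at most one branch point, and that point is simple. Over a closed curve it is \'etale by Riemann--Hurwitz, hence trivial. Over a disc it is trivial unless there are two blocks of size $2$.
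\end{proof}

\section{Arcs and stabilization}\label{arcs}
\subsection{Complexes of arcs}
Let $f$ be a cover of $\Sigma$ with $e$ simple branch points, and regard its other branch points as punctures. Fix a finite nonempty set $P$ in an interval of $\partial\Sigma$.

An \emph{arc} is an isotopy class of embedded paths from a point $p\in P$ to a simple branch point. Its \emph{monodromy} is a transposition of $f^{-1}(p)$. A \emph{system} is a set of arcs that end at distinct branch points and can be drawn disjointly away from $P$. The arcs of a system are ordered from left to right. The simplicial complex of all systems is $(e-2)$-connected \cite[Proposition 7.2]{HW}.

Slitting $\Sigma$ along a system $\rho$ gives a cover $f_\rho$ with $e-|\rho|$ simple branch points, and it splits each initial point into several points of $P$. Let $\G(f)$ be the complex of systems $\rho$ for which $f_\rho$ has the same monodromy group as $f$. Let $k-\ell(f)$ be the number of orbits of the group generated by the transpositions in the monodromy group of $f$. We say \emph{$m$-acyclic} when reduced homology vanishes in degrees at most $m$.

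The next argument follows Harer \cite{Ha2}. A version for simple covers of a disc is in \cite[\S3.1]{We}.

\begin{lem}\label{harer}
The complex $\G(f)$ is $(e-\ell(f)-2)$-acyclic. In particular, it is $(e-k-1)$-acyclic.
\end{lem}
\begin{proof}
We induct on $e$. Call an arc of a system $\rho$ \emph{essential} if restoring its branch point enlarges the monodromy group of $f_\rho$, and let $\rho_0\subset\rho$ be the set of essential arcs. Then $f_{\rho_0}$ and $f_\rho$ have the same monodromy group, and $\rho\in\G(f)$ if and only if $\rho_0$ is empty. Deleting an inessential arc preserves $\rho_0$, and deleting an essential one shrinks it.

Filter the chains of the complex of all systems, relative to $\G(f)$, by $|\rho_0|$. The graded pieces are sums of reduced chain complexes of the $\G(f_{\rho_0})$, shifted up by $|\rho_0|$. An essential arc supplies a transposition missing from the monodromy group of $f_{\rho_0}$, so $\ell(f_{\rho_0})\leq\ell(f)-1$. By induction, the graded pieces have no homology in degrees at most $e-\ell(f)-1$. The lemma follows from the long exact sequence.
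\end{proof}

Now suppose that $f$ is full, and choose a transposition $\tau_p$ of $f^{-1}(p)$ for each $p\in P$. Let $\K(f)\subset\G(f)$ be the subcomplex in which every arc starting at $p$ has monodromy $\tau_p$. When a point of $P$ is split, its copies inherit $\tau_p$. Put
\[
N(m)=(m+3)(k+1)-3 .
\]

\begin{lem}\label{fixed}
If $m\geq-1$ and $e\geq N(m)$, then $\K(f)$ is $m$-acyclic.
\end{lem}

The filtration in Step 1 is borrowed from Harr--Vistrup--Wahl \cite{HVW}. In Step 2, a pair of branch points with trivial total monodromy plays the role of the vanishing subsurfaces of Putman \cite{Pu}.

\begin{proof}
We induct on $m$, so only $\tilde H_m$ needs to be treated.

\emph{Step 1: setting aside a pair of branch points.} For now assume only that $e\geq N(m)-k+1$. The \emph{tail} of a simplex of $\G(f)$ consists of its leftmost arc not in $\K(f)$ and all arcs to the right of it. Filter the chains of $(\G(f),\K(f))$ by the size of the tail. A tail $\rho$ contributes the reduced chain complex of $\K_\rho$, shifted up by $|\rho|$. Here $\K_\rho$ is $\K(f_\rho)$, formed using only the points of $P$ to the left of $\rho$.

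If $|\rho|=j+1\geq2$, then $f_\rho$ has at least $N(m)-k-j\geq N(m-j)$ simple branch points, so $\tilde H_{m-j}(\K_\rho)=0$ by induction. Moreover, $\G(f)$ is $m$-acyclic by Lemma \ref{harer}. Hence $\tilde H_m(\K(f))$ is generated by the images of the groups $\tilde H_m(\K_a)$ for single arcs $a$.

When $e\geq N(m)$, we can apply this $k$ times in succession. So it suffices to consider a cycle $z$ lying to the left of $k$ disjoint arcs, such that every simplex of $z$, together with these arcs, has full complement. The $k$ endpoints lie in a disc that misses $z$ and contains no other branch point. A graph with $k$ vertices and $k$ edges has a cycle. By $(*)$, some smaller disc contains exactly two branch points and has trivial boundary monodromy. Replace the cover over this disc by the trivial one, obtaining a full cover $f'$. Every simplex of $z$ is still a simplex of $\K(f')$.

\emph{Step 2: moving the pair.} Given an unbranched point $y$ and a pair of sheets of $f'$ over it, let $f_y$ be the cover obtained by inserting two branch points near $y$ that join these sheets. Our $f$ has this form. Since $f'$ is full, the space of such choices is connected. So we can move $y$ along a path to a position next to the leftmost point $p\in P$, arriving with the pair of sheets $\tau_p$. Isotopy identifies the complexes $\K(f_y)$ along this path.

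Draw the vertices of $z$ in general position, with each simplex drawn disjointly. Whenever $y$ avoids these paths, they define a cycle $z_y$ in $\K(f_y)$; their monodromies do not change, because the inserted pair has trivial product. When $y$ crosses a path $a$, the cycle changes by a join $(a'-a'')*c$. Here $a'$ and $a''$ pass on the two sides of $y$, and $c$ is the link of $a$ in $z$. This link is an $(m-1)$-cycle in $\K(f'_a)$, and that complex maps to the links of both $a'$ and $a''$. The cover $f'_a$ has $e-3\geq N(m-1)$ simple branch points, so $c$ is a boundary. Hence the class of $z_y$ is constant along the path.

At the end of the path, $z_y$ lies in the star of a short arc from $p$ to one of the two inserted points. Thus $z$ is a boundary.
\end{proof}

\subsection{The spectral sequence}
Take $P$ to be the base point. Let $\Lambda$ be either the set of all transpositions or a single transposition $\{\tau\}$, and write $\G_\Lambda(f)$ for $\G(f)$ or $\K(f)$ accordingly. For a word $w$, let $\sigma_w$ be the boundary monodromy for which $\mu_w$ lands in covers with boundary monodromy $\sigma$.

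\begin{lem}\label{ss}
There is a spectral sequence
\[
E^1_{p,q}=\bigoplus_{w\in\Lambda^{p+1}}H_q(\Hur(b-p-1,\sigma_w)),\qquad p\geq-1,
\]
in which $d^1\colon E^1_{0,q}\to E^1_{-1,q}$ is the sum of the maps $\mu_\tau$. We have $E^\infty_{p,q}=0$ for $p+q\leq m$, provided that $m\leq b-k-1$ if $\Lambda$ contains all transpositions, and that $b\geq N(m)$ if $\Lambda=\{\tau\}$.
\end{lem}
\begin{proof}
Let $\Hur_p$ be the space of covers $f\in\Hur(b,\sigma)$ with a $p$-simplex of $\G_\Lambda(f)$. A simplex for $f$ determines one for each nearby cover, and distinct simplices stay distinct. So $\Hur_p$ is a manifold, \'etale over $\Hur(b,\sigma)$, and it is a covering space over each stratum.

The drawings of a given system form a contractible space. So do all drawings of $p+1$ disjoint paths from the base point to unspecified interior points. Slitting therefore gives $\Hur_p\simeq\bigsqcup_w\Hur(b-p-1,\sigma_w)$, where $w$ lists the monodromies of the arcs. We take the spectral sequence of the augmented semi-simplicial space $\Hur_\bullet\to\Hur(b,\sigma)$.

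To study its limit, filter $\Hur(b,\sigma)$ by open unions of strata. By the Thom isomorphism, the stratum of codimension $c$ contributes its $i$th homology with coefficients in $\tilde H_j(\G_\Lambda(f))$, in total degree $i+j+2c$. On this stratum $e\geq b-2c$, so $\G_\Lambda(f)$ is $(m-2c)$-acyclic by Lemmas \ref{harer} and \ref{fixed}.
\end{proof}

\begin{prop}\label{stab}
The map $\mu_\tau\colon H_q(\Hur(b-1,\sigma\tau))\to H_q(\Hur(b,\sigma))$ is surjective for $b\geq N(q-1)$ and bijective for $b\geq N(q)$.
\end{prop}
\begin{proof}
Take $\Lambda=\{\tau\}$. Braiding points with equal monodromy shows that all face maps are homotopic to $\mu_\tau$. So the differential $d^1$ leaving column $p$ is $\mu_\tau$ for even $p$, and zero for odd $p$. Induct on $q$. Since $N(j+1)-N(j)\geq2$, the inductive hypothesis gives $E^2_{p,j}=0$ for $j<q$ whenever $p+j\leq q$ and $b\geq N(q-1)$, and whenever $p+j\leq q+1$ and $b\geq N(q)$. In the first case $E^2_{-1,q}$ survives to $E^\infty$, and in the second so does $E^2_{0,q}$. These are the cokernel and kernel of $\mu_\tau$, and they vanish by Lemma \ref{ss}.
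\end{proof}

\section{Attaching bands}\label{bands}
Let $U=\mu_w$ for $w=(1\,2)(1\,2)(2\,3)(2\,3)\cdots(k-1\ k)(k-1\ k)$. It preserves boundary monodromy, commutes up to homotopy with each $\mu_\tau$, and makes any cover full. For a disc, let $F$ be the mapping telescope of $U$ starting from $\Hur(b,\sigma)$. It is connected by the Clebsch--Hurwitz theorem. By Proposition \ref{stab}, the maps $\mu_\tau$ identify the homology of these telescopes for all $b$ and $\sigma$.

In this section, $\Sigma$ is an oriented surface obtained by attaching $m$ bands to a disc, and its boundary may be disconnected. For even $b$, let $A_b(\Sigma)$ be the space of all covers, full or not, with total ramification $b$ and sheets numbered over the whole boundary. Let $A_\infty(\Sigma)$ be the telescope of $U$, applied away from the bands. A loop of covers has a \emph{crossing number} for each band: the signed number of branch points, counted with multiplicity, that cross it. The method of the next proof goes back to McDuff \cite{Mc}.

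\begin{prop}\label{band}
Suppose that $H_1(F)=0$. There is a connected space $X$ with $\pi_1(X)=\zz$ and $\pi_2(X)=0$, and a map $A_\infty(\Sigma)\to X^m$ whose homotopy fiber has the homology of $F$. In particular, $A_\infty(\Sigma)$ is connected. The induced map $H_1(A_\infty(\Sigma))\to\zz^m$ is an isomorphism, given by half the crossing numbers.
\end{prop}
\begin{proof}
Identify each band with $[0,1]^2$, attached along its vertical sides. For a finite nonempty set $I\subset(0,1)$, let $X_I$ be the space of covers of $[\min I,\max I]\times[0,1]$, of any total ramification, that are unbranched over $I\times[0,1]$ and over the horizontal sides, with sheets numbered over each horizontal side. Restriction gives maps $X_{I'}\to X_I$ for $I\subset I'$. Put $X=\hocolim_I X_I$.

For $\mathbf I=(I_1,\dots,I_m)$, let $A_{\mathbf I}\subset A_b(\Sigma)$ be the open set of covers that are unbranched over the corresponding vertical segments. The $\mathbf I$ for which $A_{\mathbf I}$ contains a given cover form a contractible poset. Hence $\hocolim A_{\mathbf I}\simeq A_b(\Sigma)$ by \cite[Theorem A.3.1]{Lu}.

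Restriction $A_{\mathbf I}\to\prod_jX_{I_j}$ is a fiber bundle. Its fiber consists of the covers of the complementary disc with prescribed boundary monodromy and total ramification. After we pass to telescopes, the fibers become copies of $F$. Shrinking $\mathbf I$ acts on fibers by gluing on fixed covers of rectangles. Deforming these to simply branched covers, we see that this map is a composite of maps $\mu_\tau$, and so is a homology isomorphism. For a map of diagrams with this property, each fiber has the homology of the homotopy fiber of the map of homotopy colimits \cite[Propositions 4 and 5]{MS}. This gives the required map to $X^m$.

To identify $X$, let $A'_I$ be the space of covers of $[0,\max I]\times[0,1]$, of any total ramification, that are unbranched over $I\times[0,1]$ and over the boundary, with sheets numbered over the union of the left, top and bottom sides. The space $\hocolim A'_I$ is weakly contractible. Indeed, for a compact family choose $\varepsilon>0$ to the left of all segments and branch points that occur. The inclusions $I\subset I\cup\{\varepsilon\}\supset\{\varepsilon\}$ then contract the family to the unbranched cover.

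Apply the preceding argument to $A'_I\to X_I$, inserting $U$ on the left. The total space stays contractible, so $X$ is connected. Over the trivial cover, the fiber is a disjoint union of copies of $F$, indexed by the total ramification in $2\zz$. Thus $\Omega X$ has the homology of this union. A loop in $X$ shifts the index by its crossing number, so the crossing number identifies $\pi_1(X)$ with $2\zz$. Finally, $\pi_2(X)=H_1(\Omega_0X)=H_1(F)=0$. The statement about $H_1$ follows from the Serre spectral sequence.
\end{proof}

\section{Covers of a disc}\label{disc}
Here $\Sigma$ is a disc. If $\sigma$ has $r$ cycles, the source has genus $g$ given by $b=2g+k+r-2$, and we write $\Hur_g(\sigma)$ for $\Hur(b,\sigma)$. This space is nonempty and connected for every $g\geq0$. Removing a simple branch point lowers $g$ by at most one.

\subsection{Degree at least six}
Let $M_g^r$ be the moduli space of genus $g$ curves with $r\geq1$ marked points and a nonzero tangent vector at each. It is a classifying space for the mapping class group with $r$ boundary circles. We use the following results \cite{Ha1,AC1,AC2,KS}. For $g\geq3$, we have $H_1(M_g^r)=0$ and $H^2(M_g^r;\zz)=\zz\lambda$. For $g\geq4$, we have $H_2(M_g^r)=\zz$.

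Suppose that the cycles of $\sigma$ have lengths $d_1,\dots,d_r$. Connected covers of the disc can be identified with tuples $(C,p_i,v_i,f)$, where $(C,p_i,v_i)\in M_g^r$ and $f\in H^0(C,\O(\sum d_ip_i))$ has leading coefficient $1$ at $p_i$ with respect to $v_i$. By Lemma \ref{full}, we may use this space in place of $\Hur_g(\sigma)$ to compute $\pi_1$ and $H_2$.

\begin{prop}\label{six}
Let $k\geq6$.
\begin{enumerate}
\item For $g\geq3$ and every $\sigma$, we have $H_1(\Hur_g(\sigma))=0$.
\item The map $\lambda\colon H_2(\Hur_g(\id))\to\zz$ is an isomorphism for $g\geq4$. For $g=3$, it is surjective with finite kernel.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: $H_1$ in genus $3$.} The divisor $D=\sum d_ip_i$ has degree at least $2g$, so it is nonspecial and base point free. Hence the map from the space of tuples to $\M_{3,r}$ is smooth and surjective. Its fiber is obtained from $H^0(\O(D))$ by deleting the $r$ hyperplanes where a leading coefficient vanishes, and then extracting a $d_i$th root of the $i$th leading coefficient for each $i$.

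Subtracting up to three of the points $p_i$ from $D$ leaves an effective divisor of degree at least $3$, which is nonspecial for general $p_i$. So in a general fiber, any three or fewer of the hyperplanes are independent. By Zariski's theorem, their complement has fundamental group $\zz^r$. Consequently the general fiber maps to $\prod_i(T_{p_i}C\smallsetminus0)$ by an isomorphism on $\pi_1$.

For a smooth surjection of smooth varieties with connected general fiber, the fundamental groups of the general fiber, total space and base form a right exact sequence \cite[Lemma 1.5]{No}. This applies here, because curves with automorphisms have codimension at least $2$ in $\M_{3,r}$. Comparing with the extension $1\to\zz^r\to\pi_1(M_3^r)\to\pi_1(\M_{3,r})\to1$ gives $\pi_1(\Hur_3(\sigma))\cong\pi_1(M_3^r)$. This group is perfect.

\emph{Step 2: $H_1$ in genus $g\geq4$.} Use Lemma \ref{ss} with all transpositions. The limit vanishes for $p+q\leq2g-2$. For $p\leq g-1$, every space in column $p$ is nonempty and connected. In this range the row $q=0$ is the augmented complex of all words, with faces deleting letters, and that complex is exact. Thus
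\begin{equation}\label{row}
E^2_{p,0}=0\qquad\text{for }p\leq g-2.
\end{equation}
In particular, $H_1(\Hur_g(\sigma))$ is generated by the images of the maps $\mu_\tau$. Their sources have genus at least $3$ and smaller $b$, so (1) follows by induction.

\emph{Step 3: a class with $\lambda=1$.} Let $\gamma$ be a $k$-cycle. In genus $3$, the space of tuples for $\gamma$ is an affine bundle over $M_3^1$. Choose $x\in H_2(\Hur_3(\gamma))$ with $\lambda(x)=1$. For $g\geq3$, put $x_g=\mu_w(x)\in H_2(\Hur_g(\id))$, where $w$ is a word of the appropriate length and product that generates $S_k$. By the Clebsch--Hurwitz theorem, $x_g$ does not depend on $w$. Therefore
\begin{equation}\label{xg}
\lambda(x_g)=1\qquad\text{and}\qquad\mu_\tau^2(x_g)=x_{g+1}\quad\text{for every }\tau.
\end{equation}

\emph{Step 4: $H_2$ in genus $3$ and $4$.} Put $D=p_1+\dots+p_k$. Let $Y$ parametrize a point of $M_g^k$ together with a nonconstant $f\in H^0(\O(D))$. For $J\subset\{1,\dots,k\}$, let $Y_J\subset Y$ be cut out by the polar coefficients at the $p_j$ with $j\in J$, so that $f$ is a section of $\O(D_J)$, where $D_J=\sum_{i\notin J}p_i$.

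The obstruction to extending $f$ along a deformation of the pointed curve is given by the map $H^1(T_C(-D))\to H^1(\O(D_J))$ induced by $df$. This map is surjective, since $df\colon T_C(-D)\to\O(D_J)$ has torsion cokernel. So $Y_J$ is smooth of codimension $|J|$, and the $Y_i$ form a normal crossings divisor in $Y$. Rescaling the $v_i$ identifies its complement with the product of $(\cc^*)^k$ and the space of connected covers. We record three facts.
\begin{itemize}
\item $H_1(Y)=0$ and $H_2(Y)=H_2(M_g^k)$. Where $D$ is nonspecial, $Y$ is a bundle with fiber $\cc\times(\cc^{k-g}\smallsetminus0)$, and $k-g\geq2$. Special divisors occur only for $(k,g)=(6,4)$. They have codimension $3$ in $M_g^k$ and codimension $2$ in $Y$.
\item $H_1(Y_i)=0$. The divisor $D_i$ is nonspecial outside codimension $2$ in $M_g^k$. Over the nonspecial locus, a dense open subset of $Y_i$ is a bundle with fiber $\cc\times(\cc^{k-g-1}\smallsetminus0)$. This fiber is simply connected unless $(k,g)=(6,4)$. In that case we get the $\cc^*$-bundle of the line bundle $H^0(\O(D_i))/\cc$. The sequence $0\to\O\to\O(D_i)\to\O_{D_i}(D_i)\to0$ shows that its class is $\lambda$. This class is primitive, so $H_1$ again vanishes.
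\item $Y_{ij}$ is connected, since a dense open subset fibers with connected fibers over a Hurwitz space of degree $k-2$.
\end{itemize}
Take any field $\ff$ if $g=4$, and take $\ff=\qq$ if $g=3$. The Leray spectral sequence for the complement of a normal crossings divisor gives
\[
\dim H^2\Big(Y\smallsetminus\bigcup_iY_i;\ff\Big)\leq1+\binom k2 .
\]
By the K\"unneth formula, $\dim H^2(\Hur_g(\id);\ff)\leq1$. So $H_2(\Hur_4(\id))$ is cyclic and $H_2(\Hur_3(\id))$ has rank at most $1$. Together with \eqref{xg}, this proves (2) for $g=3,4$.

\emph{Step 5: $H_2$ in genus $g\geq5$.} For every $\sigma$, we have $E^2_{2,0}=0$ by \eqref{row} and $E^1_{1,1}=0$ by (1). Hence $H_2(\Hur_g(\sigma))$ is generated by the images of the maps $\mu_\tau$.

Start with $\sigma=\id$ and apply this repeatedly. As long as the $j$ transpositions removed so far form a forest, their product has $k-j$ cycles, so the genus is still $g$. We may therefore continue until their graph has a cycle. By $(*)$, the group $H_2(\Hur_g(\id))$ is then generated by the images of $H_2(\Hur_{g-1}(\id))$ under the maps $\mu_\tau^2$. By induction and \eqref{xg}, it is generated by $x_g$.
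\end{proof}

\subsection{Degrees four and five}
\begin{prop}\label{stable}
For every $k\geq4$, we have $H_1(F)=0$, and $\lambda\colon H_2(F)\to\zz$ is an isomorphism.
\end{prop}
\begin{proof}
By Proposition \ref{six}, we may assume that $k=4$ or $5$. Take $\sigma=\id$ and $g\gg0$.

\emph{Step 1: the parametrization.} By the theorems of Casnati--Ekedahl and Casnati, in the form of \cite[\S\S3--4]{LVW}, the stack of Gorenstein algebras of rank $k$ is open in a quotient $[V/G]$. Here $G$ is an extension of $\Gm$ by $\SL_3\times\SL_2$ or $\SL_4\times\SL_5$, and $V$ is a representation of dimension $\dim G$. A $G$-bundle gives two vector bundles, the first of which is $E$.

The locus of curvilinear algebras has complement of codimension at least $3$ in $V$. One can see this by counting points: over $\ff_q$, the stack $[V/G]$ has mass $1+q^{-1}+3q^{-2}+O(q^{-3})$. The algebras that are reduced, or have one double point, one curvilinear triple point, or two double points, already have this mass.

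Consider $G$-bundles on $\pp^1$ of the appropriate degree, trivialized at $\infty$. Their stack has the homotopy type of a component of $\Omega^2BG$ \cite{AB}. So it is simply connected, with $H_2=\pi_3(G)=\zz^2$. A dual basis is given by the classes $a_2',b_2'$ of \cite{CL}, the pushforwards of $c_2$ of the two vector bundles.

Restrict to the open substack where $E$ is ample and all summands of the associated $V$-bundle have degree at least $6$. Its complement has codimension at least $2$. Over it, let $\mathscr X$ be the affine bundle of sections whose value at $\infty$ is a fixed vector representing the algebra $\cc^k$. Outside codimension $2$ in the Hurwitz space, each of the two vector bundles is balanced or one step from balanced \cite[proofs of Lemmas 5.1 and 6.1]{CL}. So, up to codimension $2$, the space $\Hur_g(\id)$ is the locus of smooth covers in $\mathscr X$.

The sections in $\mathscr X$ separate $2$-jets at any two finite points. Outside codimension $2$, they therefore have curvilinear fibers. Among $1$-jets with curvilinear value, those with singular total space have a single component of codimension $2$, namely the jets tangent to the orbit of algebras with one double point. It follows that, up to codimension $2$, the complement of the smooth covers is an irreducible smooth divisor $\Delta$ of covers with exactly one node.

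By \cite[Lemmas 5.4 and 6.3]{CL}, the class $8a_2'+b_2'$ for $k=4$, or $7a_2'+b_2'$ for $k=5$, vanishes on smooth covers. (Their class $a_1$ is zero here because of the trivialization at $\infty$.) This class is primitive, so it equals $\pm[\Delta]$. Also $\lambda=-a_2'$. The Gysin sequence
\[
H_1(\Delta)\xrightarrow{t}H_2(\Hur_g(\id))\to H_2(\mathscr X)\xrightarrow{[\Delta]}\zz\to H_1(\Hur_g(\id))\to0
\]
now shows that $H_1(\Hur_g(\id))=0$, and that $\lambda$ identifies the cokernel of the tube map $t$ with $\zz$. In particular, $H_1(F)=0$.

\emph{Step 2: the tubes vanish in $F$.} We may take $\Delta$ inside the space $\mathcal N$ of covers obtained from a smooth cover by identifying two unramified points in one fiber. The tube map is defined on $H_1(\mathcal N)$ and commutes with $U$, so we may pass to telescopes. Let $\mathcal N^\circ\subset\mathcal N$ be the dense open set where that fiber is entirely unramified. Deleting a small disc around the image of the node identifies the telescope of $\mathcal N^\circ$, up to homotopy, with $A_\infty(\text{annulus})/(S_2\times S_{k-2})$. Here the node joins sheets $1$ and $2$.

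Let $l_{12}$ and $l_{34}$ be the loops in which a simple branch point with monodromy $(1\,2)$, respectively $(3\,4)$, closely circles the image of the node. They generate the abelianization of $S_2\times S_{k-2}$. The square of $l_{34}$ has crossing number $2$, so it generates $H_1(A_\infty(\text{annulus}))$ by Proposition \ref{band}. Thus $l_{12}$ and $l_{34}$ generate the stable $H_1$ of $\mathcal N^\circ$, and hence that of $\mathcal N$.

The loop $l_{34}$ is contractible in $\mathcal N$. In the tube over $l_{12}$, only three branch points move, all with monodromy $(1\,2)$, inside a small disc. So this tube comes from $H_2$ of the braid group on three strands, which is zero.
\end{proof}

\section{Closed targets}\label{closed}
\begin{proof}[Proof of Theorem \ref{top}]
When $g=3$, all $3$-equivalences below are over $\zz$. Both $\Hp$ and $\Pc^n$ are topologically locally trivial over $S$, so we may assume that the target is a single curve $B$. Choose $\infty\in B$, and let $\Sigma$ be the complement of a small disc around it. Put $Q=\Pic^n(B)\times B\Gm$, where the second factor records $\lambda$. Then $\Pc^n\times B\Gm=Q\times B\Gm$, where the last factor records the fiber of $\det E$ at $\infty$.

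\emph{Step 1: the map $\Hur(b,\id)\to Q$ is a $3$-equivalence.} For $h=0$ and $k\geq6$, this is Proposition \ref{six}. So assume (a). Since $b+1\geq N(2)=5k+2$, Proposition \ref{stab} shows that $\Hur(b,\id)\to A_\infty(\Sigma)$ is a $3$-equivalence. By Proposition \ref{stable}, so is $\lambda\colon F\to B\Gm$. Proposition \ref{band} now gives $3$-equivalences
\[
A_\infty(\Sigma)\to X^{2h}\times B\Gm\to(S^1)^{2h}\times B\Gm .
\]
The map to the torus is given on $H_1$ by half the crossing numbers. The same is true of the map to $\Pic^n(B)$, because $(\det E)^{\otimes2}$ is the line bundle of the branch divisor. So these maps are homotopic, which proves the claim.

We also note that $\Hur(b-1,(1\,2))$ is connected and that its $H_1$ surjects onto $H_1(Q)$. Under (a) this follows from Proposition \ref{stab}, and for $h=0$ it follows from the Clebsch--Hurwitz theorem.

\emph{Step 2: the fiber over $\infty$.} Let $W$ be the smooth stack of length $k$ schemes that are reduced except for at most one double point. It is the union of $BS_k$ and the discriminant divisor $W_1=B(\Gm\times S_{k-2})$. We claim that $\det E\colon W\to B\Gm$ is a $3$-equivalence.

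The meridian of $W_1$ is a transposition, so $W$ is simply connected. In the Gysin sequence
\[
H_1(S_{k-2})\to H_2(S_k)\to H_2(W)\xrightarrow{[W_1]}\zz\to H_1(S_k)=\zz/2\zz\to0,
\]
the first map sends $(3\,4)$ to the torus of the commuting pair $(1\,2),(3\,4)$. By Schur's calculation, this torus generates $H_2(S_k)=\zz/2\zz$. Thus $[W_1]$ identifies $H_2(W)$ with $2\zz$. The claim follows, since $[W_1]=2c_1(E)$ and $H_3(B\Gm)=0$.

Let $\Hp'\subset\Hp$ consist of the full covers with at most simple branching over $\infty$. Its complement has codimension at least $2$ by Lemma \ref{full}. On $\Hp'$, the map $\Phi$ factors through a map $\Psi\colon\Hp'\to Q\times W$ that is transverse to $Q\times W_1$. Over the two strata of $W$, the map $\Psi$ is, up to homotopy,
\[
[\Hur(b,\id)/S_k]\to Q\times BS_k\qquad\text{and}\qquad[\Hur(b-1,(1\,2))/(S_2\times S_{k-2})]\to Q\times W_1 .
\]
By Step 1, the first map is a $3$-equivalence. The second has connected source and is surjective on $H_1$, so its relative cohomology vanishes in degrees $0$ and $1$. The relative Gysin sequence shows that $\Psi$ is a $3$-equivalence, and hence so is $\Phi$.
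\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{hodge}, only the failure for $g=3$ remains. The capping map $H_2(M_3^1)\to H_2(\M_3)$ is an isomorphism, and both groups are $\zz\oplus\zz/2\zz$ \cite{KS,Sa}. As in Step 3 of Proposition \ref{six}, the torsion element lifts to a torsion class in $H_2(\Hur_3(\gamma))$. Let $x$ be its image in $H_2(\Hp)$.

Some class in $H^2(\M_3;\zz/2\zz)$ is nonzero on $x$. On the other hand, every integral class vanishes on $x$. So does every class pulled back along $\Phi$, since on $\Hur_3(\gamma)$ this map factors through $B\Gm\times B\Gm$, whose $H_2$ is torsion free. Suppose that the Brauer class defined by our class came from $\Pc^n$. It would then come from a $2$-torsion class there, by the surjectivity of $\Br(\Pc^n)\to\Br(\Hp)$ onto it and the injectivity noted below, and the Kummer sequence would make our class vanish on $x$. Here injectivity holds because $\Phi$ is an isomorphism on $\Pic$ and is surjective on $H_2$, hence injective on $H^2(\mu_r)$ for all $r$. This contradiction shows that $\Br(\Pc^n)\to\Br(\Hp)$ is not surjective.
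\end{proof}

\subsection{Generating line bundles}
On the universal curve over $\Pc^n$, let $\xi$ be the class of the universal line bundle and $K$ the relative canonical class. Write $\langle\,,\rangle$ for the Deligne pairing and $\lambda_B$ for the Hodge class of the target. By Riemann--Roch, the class $\zeta=\frac12(\langle\xi,\xi\rangle+\langle\xi,K\rangle)$ is integral.

\begin{proof}[Proof of Corollary \ref{explicit}]
For $S=\BPGL_2$, twisting by a power of the canonical bundle identifies $\Pc^n$ with $\BPGL_2\times B\Gm$ if $n$ is even, and with $\BGL_2$ if $n$ is odd. The Brauer groups are $\zz/2\zz$, generated by the universal conic, and $0$, respectively. The Picard group is freely generated by $\epsilon a_1$, where $a_1=-\frac12\langle\xi,K\rangle$, and $\epsilon=1$ or $2$ according as $n$ is even or odd. With the theorem of \cite{CL} for $k=4,5$, this proves (1).

For a fixed target, $\Pc^n\cong J\times B\Gm$, which gives (2). For $S=\M_h$ with $h\geq3$, the group $\Pic(\Pc^n)$ is free on $\lambda_B$, $\zeta$ and $\langle\xi,K\rangle$ by Melo--Viviani \cite{MV}. For $h\geq4$, we have $\Br(\Pc^n)=0$ by Fringuelli--Pirisi \cite{FP}. This gives (3).
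\end{proof}

\subsection{Simple branching}
The complement of $\Hp^s$ is the union of two divisors: $T$, where there is a point of triple ramification, and $D$, where two ramification points share a fiber. Both are irreducible in the cases of Corollary \ref{simple}. Indeed, placing the special branch point at $\infty$ reduces this to the connectedness of $\Hur(b-2,\sigma)$. That follows from the Clebsch--Hurwitz theorem for $h=0$, and from Proposition \ref{stab} and Step 1 of the proof of Theorem \ref{top} for $b>5k$.

\begin{proof}[Proof of Corollary \ref{simple}]
In both cases $\Pic(\Hp)$ is torsion free, so we may compute rationally. Let $R$ be the ramification divisor of the universal cover, and let $\pi$ be the projection of the universal source to $\Hp$. The source has relative canonical class $R+K$, and $R$ pushes forward to $2\xi$. Mumford's formula gives
\[
12\lambda=\pi_*(R^2)+4\langle\xi,K\rangle+12k\lambda_B .
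\]
Triple ramification occurs where the second derivative vanishes along $R$. Hence
\[
T=\pi_*\big(R\cdot(2R+K)\big)=24\lambda-6\langle\xi,K\rangle-24k\lambda_B .
\]
The discriminant of the branch divisor vanishes to order $3$ on $T$ and to order $2$ on $D$, so
\[
3T+2D=\delta:=\langle2\xi,2\xi+K\rangle=8\zeta-2\langle\xi,K\rangle .
\]
Put $\eta=\lambda-k\lambda_B-\zeta$, so that $\Pic(\Hp)=\Pic(\Pc^n)\oplus\zz\eta$. The formulas above give $T=3\delta+24\eta$, and therefore $4T+3D=-12\eta$. The matrix $\left(\begin{smallmatrix}3&2\\4&3\end{smallmatrix}\right)$ is invertible over $\zz$, so excision yields
\[
\Pic(\Hp^s)\cong\Pic(\Pc^n)/\langle\delta\rangle\oplus\zz/12\zz .
\]
For $h=0$, we have $\langle\xi,\xi\rangle=2na_1$ and $\delta=4(b-1)a_1$, which gives (1). For $h\geq3$, the class $\delta$ is twice a primitive element of $\zz^3$, which gives (2).
\end{proof}

\end{document}
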